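# Kühnel's conjecture, homological minors, and halving hyperplanes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kühnel's generalized Heawood inequality, with its sharp constant, for almost embeddings into arbitrary topological manifolds. We also prove that every $n$-vertex $k$-complex with $f_k\ge t f_{k-1}$ has a complete multipartite homological minor of order $\Omega(t/\log n)$. This gives an extremal $q$-fold van Kampen–Flores theorem for manifolds, an overlap theorem for arbitrary complexes, and the second selection lemma in $\mathbb R^d$ with exponent $d+1+o(1)$. Consequently, $n$ points in $\mathbb R^d$ have $O(n^{d-1/d}\log n)$ halving hyperplanes. This improves the known bound in every dimension $d\ge4$.

## 1. Results

Complexes are finite, $f_i$ is the number of $i$-faces, and $\Delta_n^{(k)}$ is the $k$-skeleton of the $n$-simplex. Throughout, $k,d\ge1$ and logarithms are natural. Manifolds are topological and need not be compact or triangulable. A boundary can be removed by attaching an open collar, so in proofs we assume there is none.

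A continuous map $g:|K|\to M$ is an *almost $q$-embedding* if the images of any $q$ pairwise disjoint faces have no common point. For $q=2$ it is an *almost embedding*.

### 1.1. Kühnel's conjecture

Kühnel [Kü] conjectured that if $\Delta_n^{(k)}$ embeds in a compact $(k-1)$-connected $2k$-manifold $M$, and $b=\dim H_k(M;\mathbb F_2)$, then
$$\binom{n-k-1}{k+1}\le\binom{2k+1}{k+1}b. \tag{1}$$
Goaoc, Mabillard, Paták, Patáková, Tancer and Wagner [G+] proved $b=\Omega(n)$, and conjectured (1) for almost embeddings into any $2k$-manifold. For PL manifolds, Paták and Tancer [PT] improved the linear bound, and Dzhenzher and Skopenkov [DS] proved $b=\Omega(n^2)$.

For PL embeddings into PL manifolds, Kühnel's inequality is claimed in Adiprasito's work on the hard Lefschetz theorem [Ad], combined with [AP]; see [DS] for a critical discussion. The paper [Ad] also gives the Grünbaum–Kalai–Sarkaria inequality $f_k\le(k+2)f_{k-1}$ for PL embeddings into $\mathbb R^{2k}$. Our proof is independent of these works and needs no PL hypothesis.

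**Theorem 1.** *Let $M$ be a $2k$-manifold and $b=\dim H_k(M;\mathbb F_2)$.*

*(a) If $\Delta_n^{(k)}$, $n\ge 2k+2$, almost embeds in $M$, then (1) holds.*

*(b) If a $k$-complex almost embeds in $M$, then $f_k\le(k+2)f_{k-1}+\binom{2k+1}{k+1}b$.*

Part (a) proves the conjectures of [Kü] and [G+]. Part (b) includes the Grünbaum–Kalai–Sarkaria inequality for topological embeddings, in particular for 2-complexes in $\mathbb R^4$. Both parts also hold for $\mathbb Z_2$-embeddings, that is, general position maps in which disjoint $k$-faces cross an even number of times.

### 1.2. Homological minors

The method of [G+] is to find a homologically trivial copy of a small complex inside a large complete one. We do this inside every sufficiently dense complex.

Let $L=[s]^{*(k+1)}$. Its vertices are the pairs $(i,j)$ with *colour* $i\in\{0,\dots,k\}$ and $j\in[s]$. Its faces are the sets of vertices with distinct colours. An *$s$-model* in a $k$-complex $K$ over a field $\mathbb F$ consists of

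- pairwise disjoint vertex sets $A_w$ of $K$, indexed by the vertices $w$ of $L$, and
- a chain map $\varphi:\tilde C_*(L;\mathbb F)\to\tilde C_*(K;\mathbb F)$ of augmented complexes with $\varphi(\emptyset)=\emptyset$,

such that every face occurring in $\varphi(\tau)$ has one vertex in each $A_w$, $w\in\tau$. This makes $L$ a homological minor of $K$ in the sense of Wagner [Wa], who found complete homological minors in random complexes. The next theorem is an analogue, for arbitrary complexes, of Mader's theorem on graph minors.

**Theorem 2.** *For every $k$ there is a constant $\Gamma_k$ with the following property. Let $K$ be a $k$-complex with at most $n$ vertices, let $s\ge1$ and $b\ge0$, and let $\xi:C_k(K;\mathbb F)\to\mathbb F^b$ be linear. If*
$$f_k>\Gamma_k\big((s\log n)f_{k-1}+(s\log n)^{k+1}b\big),$$
*then $K$ has an $s$-model over $\mathbb F$ such that $\xi\circ\varphi$ vanishes on all $k$-cycles of $L$.*

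**Theorem 3.** *Let $q$ be a power of a prime $p$. Let $M$ be a connected $d$-manifold with $d(q-1)\le qk$, and let $b=\dim H_k(M;\mathbb F_p)$. If a $k$-complex with $n$ vertices has an almost $q$-embedding in $M$, then*
$$f_k=O_k\big((q\log n)f_{k-1}+(q\log n)^{k+1}b\big).$$

For $\Delta_n^{(k)}$ this gives $n/\log n=O_k\big(q(b+1)^{1/(k+1)}\big)$, whereas [G+] gives $n=O_{k,q}(b+1)$.

For $M=\mathbb R^d$ it gives $f_k=O_{k,q}(n^k\log n)$. When $d(q-1)=qk$ this is optimal up to the logarithm, as a generic map of the cone over a complete $(k-1)$-complex shows.

### 1.3. Overlap, point selection and halving hyperplanes

Gromov's overlap theorem [Gr, DKW] requires an expansion hypothesis. The following version does not.

**Theorem 4.** *Let $K$ be a $d$-complex with at most $n$ vertices, and put $t=f_d/f_{d-1}$. For every continuous $g:|K|\to\mathbb R^d$, some point lies in the images of $\Omega_d\big((t/\log n)^{d+1}\big)$ of the $d$-faces.*

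Disjoint unions of complete complexes show that this is optimal up to the logarithm.

**Theorem 5.** *Let $S$ be a set of $n$ points in $\mathbb R^d$.*

*(a) For any family $\mathcal F$ of $\varepsilon\binom n{d+1}>0$ subsets of $S$ of size $d+1$, some point lies in the convex hulls of*
$$\Omega_d\left(\Big(\frac{\varepsilon}{\log(2/\varepsilon)}\Big)^{d+1}\binom n{d+1}\right)$$
*members of $\mathcal F$.*

*(b) If $d\ge 2$ and $S$ is in general position, then $O_d(n^{d-1/d}\log n)$ of the hyperplanes spanned by $S$ have $(n-d)/2$ points on each side.*

These problems go back to [BFL] and [ABFK], the latter giving the selection exponent $(4d+1)^{d+1}$. The comparison with the best previous results is as follows, with $\delta>0$ arbitrary.

| Quantity | Previous best | This paper |
|---|---|---|
| Exponent of $\varepsilon$ in (a), $d\ge3$ | $(d^4+d)(d+1)+\delta$, Rubin [Ru] | $d+1+\delta$ |
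| Halving hyperplanes, $d=4$ | $O(n^{4-1/18})$, Sharir [Sh] | $O(n^{4-1/4}\log n)$ |
| Halving hyperplanes, $d\ge5$ | $O\big(n^{d-1/(d(d-1)^4+d(d-1))+\delta}\big)$, Rubin [Ru] | $O(n^{d-1/d}\log n)$ |

In the plane the selection exponent $3+o(1)$ was known, and for $d\le3$ better bounds than (b) are known; see [Ru] for references. We do not know whether the dependence on $n$ in Theorem 2 can be removed, and we do not claim that the exponents in Theorem 5 are optimal.

Theorems 1 and 2 both start from a *stress*, a cycle with vector coefficients whose existence follows by counting dimensions. Otherwise Section 2 is independent of Sections 3–5.

## 2. Proof of Theorem 1

We use stresses in the sense of skeletal rigidity [TWW]. Approaching such inequalities through the van Kampen obstruction was proposed by Sarkaria, Nevo and Wagner (see [Wa]), and its relation to the intersection form is used in [PT]. The idea of proving nonvanishing by differentiation in characteristic 2 comes from Papadakis and Petrotou [PP].

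### 2.1. Stresses

Let $K$ have vertex set $V$, and let $F$ be a field of rational functions over $\mathbb F_2$. We work in
$$F[x_v,y_v:v\in V]/(x_v^2,y_v^2).$$
Let $\partial$ be the $F$-linear derivation with $\partial x_v=\partial y_v=1$, and let $T$ be the involution exchanging $x_v$ and $y_v$. We identify a face $\sigma$ with $x_\sigma=\prod_{v\in\sigma}x_v$, so that $\partial$ is the augmented boundary.

Let $\mathcal D(K)$ be the span of the $x_\sigma y_\tau$ with $\sigma,\tau\in K$ disjoint and possibly empty. It is stable under $\partial$ and $T$. A *Smith functional* on $K$ is a linear map $c:\mathcal D(K)\to F$ satisfying
$$c(1)=1,\qquad c(\partial X)=c(X+TX)\quad\text{for all }X\in\mathcal D(K).$$
It restricts to a Smith functional on each subcomplex.

Let $p$ be a configuration of vectors $p_v=(a_{1v},\dots,a_{2m,v})\in F^{2m}$, $v\in V$. Call it *generic* if the $a_{iv}$ are distinct members of an algebraically independent generating set of $F$. Write $p_\sigma=\bigwedge_{v\in\sigma}p_v$, and let $[\,\cdot\,]:\bigwedge^{2m}F^{2m}\to F$ be the determinant.

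A *stress* on $(K,p)$ is an $F$-valued function $\omega$ on the $m$-element faces of $K$ such that
$$\sum_{u}\omega_{\rho\cup u}\,p_u\wedge p_\rho=0\quad\text{for every $(m-1)$-element face }\rho. \tag{2}$$
The sum is over the vertices of the link of $\rho$. For $m=0$ a stress is just a scalar $\omega_\emptyset$.

Condition (2) says that, for each $m$-subset $I\subset[2m]$, the chain
$$z_I(\omega)=\sum_\sigma\omega_\sigma\det(a_{iv})_{i\in I,v\in\sigma}\;x_\sigma$$
is a cycle. By Laplace expansion, any two stresses satisfy
$$\sum_I z_I(\omega)\,Tz_{I^c}(\omega')=\sum_{\sigma,\tau}\omega_\sigma\omega'_\tau[p_\sigma\wedge p_\tau]\,x_\sigma y_\tau\ \in\mathcal D(K). \tag{3}$$
Let $Z(\omega)$ denote this element when $\omega'=\omega$. It is a $T$-invariant cycle. For $m\ge1$ we have $Z(\omega)=A(\omega)+TA(\omega)$, where
$$A(\omega)=\sum_{I\ni1}z_I(\omega)\,Tz_{I^c}(\omega)$$
is also a cycle.

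Now let $p$ be generic, $m\ge 1$ and $v\in V$. Projection with kernel $\langle e_1,p_v\rangle$ gives the configuration
$$p^v_u=\big(a_{ju}+a_{jv}a_{2u}/a_{2v}\big)_{3\le j\le 2m}\in F^{2m-2},\qquad u\ne v.$$
It is generic, because it arises from an invertible change of generators of $F$.

Put $\omega^v_\sigma=\omega_{\sigma\cup v}$. This is a stress on $(\operatorname{lk}v,p^v)$. Indeed, for $\rho\ni v$, equation (2) says that $\sum_u\omega_{\rho\cup u}\,p_u\wedge p_{\rho\setminus v}$ is divisible by $p_v$ in the exterior algebra, so the projection kills it.

**Lemma 6.** *There is $X\in\mathcal D(K)$ such that*
$$A(\omega)=X+\sum_v a_{1v}a_{2v}\,x_vy_v\,Z(\omega^v).$$

*Proof.* Let $\bar p_u$ be $p_u$ with its first coordinate replaced by $0$. By Laplace expansion, the coefficient of $x_\sigma y_\tau$ in $A(\omega)$ is $\omega_\sigma\omega_\tau[p_\sigma\wedge\bar p_\tau]$.

We have $p_v\wedge\bar p_v=a_{1v}\,e_1\wedge p_v$. So this determinant vanishes if $|\sigma\cap\tau|\ge2$. If $\sigma\cap\tau=\{v\}$, it equals
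$$a_{1v}[e_1\wedge p_v\wedge p_{\sigma\setminus v}\wedge p_{\tau\setminus v}]=a_{1v}a_{2v}[p^v_{\sigma\setminus v}\wedge p^v_{\tau\setminus v}].$$
The terms with $\sigma\cap\tau=\emptyset$ form $X$. ∎

Let $F\langle p\rangle$ be the subfield generated by all squares in $F$ and the coordinates of $p$.

**Lemma 7.** *Let $p$ be generic and let $\omega\ne0$ be a stress.*

*(i) For every Smith functional $c$ on $K$, the value $c(Z(\omega))$ is a nonzero element of $F\langle p\rangle$.*

*(ii) If $m\ge1$ and $c_v$ is a Smith functional on $\operatorname{lk}v$ for each $v$, then $\sum_va_{1v}a_{2v}\,c_v(Z(\omega^v))$ is a nonzero element of $F\langle p\rangle$.*

*Proof.* We use induction on $m$. For $m=0$, (i) holds because $c(Z(\omega))=\omega_\emptyset^2$.

Assume (i) for $m-1$, and put $\gamma_v=a_{2v}c_v(Z(\omega^v))$. All $\gamma_v$ lie in the subfield generated by the squares and the $a_{ju}$ with $j\ge2$. Some $\omega^w$ is nonzero, and then $\gamma_w\ne0$. The derivation $\partial/\partial a_{1w}$ of $F$ kills that subfield, so it sends $\sum_va_{1v}\gamma_v$ to $\gamma_w$. This proves (ii) for $m$.

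For (i), take $X$ from Lemma 6. The sum over $v$ in that lemma is $T$-invariant, so $Z(\omega)=X+TX$. Put
$$Y=\sum_va_{1v}a_{2v}\,x_vZ(\omega^v)\in\mathcal D(K).$$
Since $A(\omega)$ and all $Z(\omega^v)$ are cycles, $\partial X=Y+TY$. Therefore
$$c(Z(\omega))=c(\partial X)=c(\partial Y)=\sum_va_{1v}a_{2v}\,c(Z(\omega^v)),$$
and (ii) applies. ∎

### 2.2. The topological input

Let $\Delta_M\subset M^2$ be the diagonal, and let $T$ also denote the exchange of factors. We use the mod 2 Thom isomorphism for the fibre-bundle pair $(M^2,M^2\setminus\Delta_M)\to M$ [Sp, §§5.7, 6.2]. The cohomology of this pair vanishes below degree $2k$. In degree $2k$ it has one factor $\mathbb F_2$ for each component of $M$. The Thom class is nonzero in every factor, and so is $T$-invariant.

Evaluating the Thom class on cross products defines the symmetric intersection form $\alpha\cdot\beta$ on $H_k(M;\mathbb F_2)$. We extend scalars to $F$.

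**Lemma 8.** *Let $g:|K|\to M$ be an almost embedding of a $k$-complex. On the span of the $x_\sigma y_\tau$ with $\sigma,\tau\in K$ nonempty, there is a linear functional $U$ such that:*

1. *$U(x_\sigma y_\tau)=0$ if $\sigma\cap\tau=\emptyset$;*
2. *$U(z\,Tz')=g_*z\cdot g_*z'$ for all $k$-cycles $z,z'$;*
3. *for each vertex $v$, the map $c_v(Y)=U(x_vy_vY)$ is a Smith functional on $\operatorname{lk}v$.*

*Proof.* Let $u_{2k}$ be a relative singular cocycle representing the Thom class. Choose relative cochains $u_{2k-1},\dots,u_0$, indexed by degree, with
$$\delta u_{j-1}=u_j+Tu_j.$$
At each step the right side is a cocycle, since $(1+T)^2=0$. It is a coboundary by $T$-invariance of the Thom class when $j=2k$, and by the vanishing of cohomology when $j<2k$. The sum $u=\sum_j u_j$ vanishes on chains that avoid the diagonal, and
$$u(\partial C)=u(C+TC) \tag{4}$$
for every singular chain $C$ of $M^2$.

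We claim that $u_0(x,x)=1$ for every $x\in M$. In a chart centred at $x$, consider the discs
$$B_j=\{(y,-y):y\in\mathbb R^j,\ \|y\|_1\le1\},\qquad 0\le j\le2k.$$
Regard them as chains, using the simplices with ordered vertices $y=0,\pm e_1,\dots,\pm e_j$. For $j\ge 1$, let $B_j^+$ be the half where $y_j\ge0$. Then $B_j=B_j^++TB_j^+$, and $\partial B_j^+$ equals $B_{j-1}$ plus a chain avoiding the diagonal. By (4), $u(B_j)=u(B_{j-1})$.

The homotopy $(\lambda y,-y)$, $0\le\lambda\le1$, moves $B_{2k}$ into a fibre while its boundary avoids the diagonal. Hence $u(B_{2k})=1$, and the claim follows.

Order the vertices of $K$ and define $U(x_\sigma y_\tau)=u(g\sigma\times g\tau)$. Here $\times$ is the shuffle product, which commutes with the boundary and with $T$. Properties 1 and 2 are immediate.

For property 3, the claim gives $c_v(1)=1$. Let $Y=x_\sigma y_\tau\in\mathcal D(\operatorname{lk}v)$. The boundary of the cell $(\sigma\cup v)\times(\tau\cup v)$ consists of the cells of $x_vy_v\partial Y$, together with products of disjoint faces. Thus (4) and property 1 give $c_v(\partial Y)=c_v(Y+TY)$. ∎

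The hypothesis on $g$ entered only through property 1. For a general position map and disjoint $k$-faces, $U(x_\sigma y_\tau)$ is the parity of the number of crossings. So the lemma, and everything below in this section, also holds for $\mathbb Z_2$-embeddings.

### 2.3. Counting dimensions

We may assume $b<\infty$. Take $m=k+1$ and $p$ generic, and let $\mathcal S$ be the space of stresses. Let $H$ be $H_k(M;F)$ modulo the radical of the intersection form. Define
$$\Phi:\mathcal S\to\bigoplus_{I\subset[2m],\,|I|=m}H,\qquad \Phi(\omega)=(g_*z_I(\omega))_I.$$
For $\omega\ne0$, Lemmas 6, 7(ii) and 8 give
$$\sum_{I\ni1}g_*z_I(\omega)\cdot g_*z_{I^c}(\omega)=U(A(\omega))=\sum_va_{1v}a_{2v}\,c_v(Z(\omega^v))\ne0.$$
So $\Phi$ is injective.

The target carries the nondegenerate bilinear form $\sum_Ih_I\cdot h'_{I^c}$. By (3) and Lemma 8, this form vanishes identically on the image of $\Phi$. Hence
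$$\dim\mathcal S\le\frac12\binom{2k+2}{k+1}\dim H\le\binom{2k+1}{k+1}b. \tag{5}$$

Each equation (2) takes values in $F^{2k+2}\wedge p_\rho$, which has dimension $k+2$. Thus $\dim\mathcal S\ge f_k-(k+2)f_{k-1}$, and (5) proves Theorem 1(b).

For (a), fix a set $B$ of $k+2$ vertices of $\Delta_n^{(k)}$. For each $k$-face $\sigma$ disjoint from $B$, there is a dependence $\sum\lambda_vp_v=0$ whose support is exactly the $(2k+3)$-element set $B\cup\sigma$. The function $\omega_\tau=\prod_{v\in\tau}\lambda_v$ satisfies (2). Among the $k$-faces disjoint from $B$, it is nonzero only on $\sigma$. These $\binom{n-k-1}{k+1}$ stresses are therefore independent, and (5) gives (1). ∎

## 3. Proof of Theorem 2

Every model has the following properties.

- **(M1)** If $\sigma\cap\tau=\emptyset$, then $\varphi(\sigma)$ and $\varphi(\tau)$ use disjoint sets of vertices.
- **(M2)** If $\sigma\ne\tau$, no face occurs in both $\varphi(\sigma)$ and $\varphi(\tau)$.
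- **(M3)** If $\tau\subset\sigma$, every face occurring in $\varphi(\tau)$ is contained in a face occurring in $\varphi(\sigma)$.

The first two are clear. For the third, (M2) shows that there is no cancellation on the right of $\partial\varphi(\sigma)=\sum_{w\in\sigma}\pm\varphi(\sigma\setminus w)$.

We will find a word of a tensor product code supported on the $k$-faces of $K$, and convert it into a model one colour at a time.

### 3.1. A code

Inequality (6) below is the subspace design property of folded Reed–Solomon codes, due to Guruswami and Kopparty [GK]; we include their argument. The random partition is the method of [CCV] for packing bases of a polymatroid.

**Lemma 9.** *Let $F$ be a field with an element $\gamma$ of infinite multiplicative order. Let $n,D,s,N$ be positive integers with $n>D>1+s\log(sN)$, and put $r=nN$. There is a subspace $\mathcal C\subset(F^r)^n$ of codimension $Dr$ with the following property.*

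*For every subspace $\Lambda\subset\mathcal C$ with $\dim\Lambda\le N$, the $n$ positions can be partitioned into $A_1,\dots,A_s$ so that every projection $\Lambda\to(F^r)^{A_j}$ is injective.*

*Proof.* Identify $\mathcal C$ with the polynomials $Q$ of degree less than $(n-D)r$, with components
$$\pi_v(Q)=\big(Q(\gamma^{vr}),Q(\gamma^{vr+1}),\dots,Q(\gamma^{vr+r-1})\big),\qquad0\le v<n.$$
We first show that every subspace $\Lambda'\subset\mathcal C$ of dimension $a\le N$ satisfies
$$\sum_v\dim\pi_v(\Lambda')\ge(D-1)a. \tag{6}$$

For a basis $Q_1,\dots,Q_a$ of $\Lambda'$, put $W(x)=\det\big(Q_l(\gamma^jx)\big)_{1\le l\le a,\ 0\le j<a}$. A change of basis multiplies $W$ by a nonzero scalar. For a basis with distinct degrees, the leading coefficient is a nonzero multiple of a Vandermonde determinant in distinct powers of $\gamma$. Thus $W\ne0$, and $\deg W\le a(n-D)r$.

Let $\kappa_v=\dim(\Lambda'\cap\ker\pi_v)$, and choose a basis extending a basis of this intersection. Then $\kappa_v$ rows of the matrix vanish at each point $\gamma^{vr+i}$, $0\le i\le r-a$. So $W$ has a zero of order at least $\kappa_v$ at each of these points. Since $r-a+1\ge(n-1)N$, we obtain
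$$\sum_v\kappa_v\le a(n-D)\frac n{n-1}\le a(n-D+1).$$
This is (6).

For a set $A$ of positions, let $\Lambda_A$ be the subspace of $\Lambda$ vanishing on $A$. Let $h(t)=\mathbb E\dim\Lambda_A$, where $A$ contains each position independently with probability $t$. Differentiating and applying (6) to $\Lambda_A$ gives
$$-h'(t)=\sum_v\mathbb E\big[\dim\Lambda_{A\setminus v}-\dim\Lambda_{A\cup v}\big]\ge\mathbb E\sum_v\dim\pi_v(\Lambda_A)\ge(D-1)h(t).$$
Hence $h(1/s)\le Ne^{-(D-1)/s}<1/s$. If each position is assigned to one of $s$ classes uniformly and independently, then $\mathbb E\sum_j\dim\Lambda_{A_j}<1$. For some assignment, all $\Lambda_{A_j}$ are therefore zero. ∎

### 3.2. A word supported on $K$

Put $F=\mathbb F(\gamma)$ with $\gamma$ transcendental, and set
$$D=\lfloor(k+1)2^{k+1}s\log n\rfloor+2.$$
Partition the vertices of $K$ into $V_0,\dots,V_k$. Let $P\subset V_0\times\dots\times V_k$ be the set of $k$-faces with one vertex in each part, oriented in this order. A random partition shows that we can arrange $|P|\ge f_k\,(k+1)!/(k+1)^{k+1}$. For $\Gamma_k$ large enough, we then have
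$$|P|>Df_{k-1}+D^{k+1}b. \tag{7}$$
Since $|P|\le nf_{k-1}$ and $|P|\le n^{k+1}$, this implies $s\le D<n$ and $b+1\le n^{k+1}$. Add dummy vertices so that $|V_i|=n$ for all $i$.

For $i=k,k-1,\dots,0$ define
$$N_i=n^{2k+1}\prod_{l>i}r_l,\qquad r_i=nN_i.$$
Then $r_i=n^{(k+1)2^{k+1-i}}$ and $sN_i\le r_0$. So Lemma 9 applies with $N=N_i$, and gives a code $\mathcal C_i\subset E_i:=(F^{r_i})^{V_i}$ of codimension $Dr_i$.

A tensor $\omega\in\bigotimes_iE_i$ is an array of blocks $\omega_\sigma\in\bigotimes_iF^{r_i}$, indexed by $\sigma\in\prod_iV_i$. Let $\xi_1,\dots,\xi_b$ be the coordinates of $\xi$. For $\omega$ supported on $P$, let $\xi_\ell\omega$ be the array with blocks $\xi_\ell(\sigma)\omega_\sigma$. Consider three conditions:

- **(A)** $\omega_\sigma=0$ for $\sigma\notin P$.
- **(B)** $\omega\in\bigotimes_i\mathcal C_i$.
- **(C)** Each $\xi_\ell\omega$ has zero image in $\bigotimes_i(E_i/\mathcal C_i)$.

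Put $R=\prod_i r_i$. Condition (A) leaves $|P|R$ unknowns. Condition (B) says that, for every $i$, the restriction of $\omega$ to each line in direction $i$ lies in $\mathcal C_i\otimes\bigotimes_{l\ne i}F^{r_l}$. This imposes $DR$ equations for each line meeting $P$. Such lines correspond to distinct $(k-1)$-faces of $K$. Condition (C) imposes $bD^{k+1}R$ equations. By (7), there is a solution $\omega\ne0$.

### 3.3. Converting the factors

Given a partition $V_i=A_{i1}\sqcup\dots\sqcup A_{is}$, let $\mathcal B_i\subset F^{V_i}$ consist of the vectors whose sums over the $s$ classes are all equal. Let $\epsilon_i:\mathcal B_i\to F$ be this common sum.

For $i=0,\dots,k$ in turn, we replace $(E_i,\mathcal C_i)$ by a pair $(F^{V_i},\mathcal B_i)$ and modify $\omega$. We preserve (A)–(C), always understood for the current pairs. We also maintain that, before step $i$,
$$\omega^{(i)}:=(\epsilon_0\otimes\dots\otimes\epsilon_{i-1}\otimes\mathrm{id})\,\omega\ne0.$$

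At step $i$, the space $\bigotimes_{l\ne i}E_l$ has dimension $n^k\prod_{l>i}r_l$. By (B), $\omega$ lies in $\mathcal C_i\otimes\bigotimes_{l\ne i}\mathcal C_l$. By (C), the image of each $\xi_\ell\omega$ in $E_i\otimes\bigotimes_{l\ne i}(E_l/\mathcal C_l)$ lies in $\mathcal C_i\otimes\bigotimes_{l\ne i}(E_l/\mathcal C_l)$.

A tensor in $\mathcal C_i\otimes E'$ involves a subspace of $\mathcal C_i$ of dimension at most $\dim E'$. So in these $b+1$ statements we may replace $\mathcal C_i$ by one subspace $\Lambda\subset\mathcal C_i$ with
$$\dim\Lambda\le(b+1)\,n^k\prod_{l>i}r_l\le N_i.$$

Choose a functional $\eta$ on $\Lambda$ with $(\eta\otimes\mathrm{id})\,\omega^{(i)}\ne0$. Let $A_{i1},\dots,A_{is}$ be the partition that Lemma 9 gives for $\Lambda$. Each projection $\Lambda\to(F^{r_i})^{A_{ij}}$ is injective, so $\eta$ factors through it. Hence there are functionals $\lambda_v:F^{r_i}\to F$, $v\in V_i$, such that
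$$\sum_{v\in A_{ij}}\lambda_v(z_v)=\eta(z)\qquad\text{for all }z\in\Lambda,\ j\in[s].$$
The blockwise map $\lambda=(\lambda_v):E_i\to F^{V_i}$ thus sends $\Lambda$ into $\mathcal B_i$, and $\epsilon_i\lambda=\eta$ on $\Lambda$.

Apply $\lambda$ to the $i$th factor of $\omega$. Since $\lambda$ acts blockwise, this preserves (A) and commutes with multiplication by $\xi_\ell$. Since $\lambda(\Lambda)\subset\mathcal B_i$, conditions (B) and (C) hold for the new pair. The choice of $\eta$ gives $\omega^{(i+1)}\ne0$. This completes step $i$.

At the end, $\omega\in\bigotimes_i\mathcal B_i$ satisfies (A) and (C), and we can scale it so that $(\bigotimes_i\epsilon_i)\omega=1$. With the partitions fixed, these are linear equations with coefficients in $\mathbb F$. So they have a solution over $\mathbb F$, which we use from now on.

### 3.4. The model

The augmented chain complexes of $L$ and of $V_0*\dots*V_k$ are $\bigotimes_i(\mathbb F^s\to\mathbb F)$ and $\bigotimes_i(\mathbb F^{V_i}\to\mathbb F)$, where each arrow sums the coordinates. A vector $\beta\in\mathcal B_i$ defines a chain map between the $i$th factors by
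$$j\mapsto\beta|_{A_{ij}},\qquad\emptyset\mapsto\epsilon_i(\beta)\,\emptyset.$$
This depends linearly on $\beta$. Taking tensor products, $\omega$ defines a chain map $\varphi$ with $\varphi(\emptyset)=\emptyset$, and this is an $s$-model in $V_0*\dots*V_k$.

It sends the top face $(j_0,\dots,j_k)$ to the restriction of $\omega$ to $\prod_iA_{ij_i}$. By (A) and (M3), it is a model in $K$.

Finally, the $k$-cycles of $L$ are spanned by the tensors $\bigotimes_i(e_{j_i}-e_{j_i'})$. The value of $\xi_\ell\circ\varphi$ on such a cycle is obtained by applying to $\xi_\ell\omega$ the tensor product of the functionals
$$\beta\mapsto\sum_{v\in A_{ij_i}}\beta_v-\sum_{v\in A_{ij_i'}}\beta_v.$$
The $i$th functional vanishes on $\mathcal B_i$, so this value is zero by (C). ∎

## 4. Proofs of Theorems 4 and 5

We apply Gromov's filling argument [Gr], in the form given in [DKW], to a model. In this section $L=[s]^{*(d+1)}$ and coefficients are in $\mathbb F_2$. For $\alpha\in\tilde C^j(L)$, $-1\le j\le d$, put $\|\alpha\|=|\operatorname{supp}\alpha|/s^{j+1}$. The following expansion property is standard.

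**Lemma 10.** *Every coboundary $\alpha\in\tilde C^j(L)$, $0\le j\le d$, equals $\delta\beta$ for some $\beta$ with $\|\beta\|\le2^{2d+1}\|\alpha\|$.*

*Proof.* Choose a vertex $a_i$ of each colour $i$. For a face $\tau$ of dimension less than $d$, let $i$ be its first missing colour, and put
$$h(\tau)=(\tau_0+a_0)\otimes\dots\otimes(\tau_{i-1}+a_{i-1})\otimes a_i\otimes\tau_{>i}.$$
Here $\tau_l$ is the vertex of $\tau$ of colour $l$, and $\tau_{>i}$ is the part of $\tau$ with colours above $i$.

On such faces $\partial h+h\partial=\mathrm{id}$. To see this, define maps on the $i$th tensor factor by $h_i(\emptyset)=a_i$, $h_i(v)=0$, $\pi_i(\emptyset)=0$ and $\pi_i(v)=v+a_i$. Then $\partial h_i+h_i\partial=\mathrm{id}+\pi_i$, and $h=\sum_i\pi_0\otimes\dots\otimes\pi_{i-1}\otimes h_i\otimes\mathrm{id}$. So $\partial h+h\partial$ telescopes to $\mathrm{id}+\bigotimes_i\pi_i$, and the last term kills every face with a missing colour.

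It follows that $\partial h\partial=\partial$. As $\alpha$ is a coboundary, $\beta=\alpha\circ h$ satisfies $\delta\beta=\alpha$.

Now choose the $a_i$ uniformly, and choose $\tau$ uniformly among the $(j-1)$-faces with a given colour set. Then $h(\tau)$ is a sum of at most $2^d$ faces, each uniformly distributed among the faces with its colour set. So $\Pr[\beta(\tau)\ne0]\le2^d\|\alpha\|$. Summing over the at most $2^{d+1}$ colour sets gives $\mathbb E\|\beta\|\le2^{2d+1}\|\alpha\|$. ∎

### Proof of Theorem 4

If $t\le\Gamma_d\log n$, one face suffices. Otherwise Theorem 2, with $b=0$, gives an $s$-model $\varphi$ over $\mathbb F_2$ with $s\ge t/(2\Gamma_d\log n)$. Suppose that every point lies in the images of at most $\theta s^{d+1}$ of the $d$-faces of $K$. We derive a contradiction when $\theta=\theta(d)>0$ is small.

For a nonempty face $\tau\in L$, let $X_\tau$ be the union of the images of the closed faces occurring in $\varphi(\tau)$. By (M2), each point lies in at most $\theta s^{d+1}$ of the sets $X_\sigma$ with $\dim\sigma=d$.

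Each $j$-face of $L$ lies in $s^{d-j}$ top faces, and distinct $j$-faces with the same colour set lie in no common top face. By (M3), each point therefore lies in at most $2^{d+1}\theta s^{j+1}$ of the sets $X_\tau$ with $\dim\tau=j$. By compactness, the same holds for the $\eta$-neighbourhoods of these sets, for some $\eta>0$.

Take a cube containing $g(|K|)$. Let $\mathcal T$ be a standard grid triangulation of it with mesh less than $\eta$, so that each simplex lies in $O_d(1)$ others. Compose $\varphi$ with a subdivision of $K$ and a simplicial approximation of $g$. This gives an augmentation-preserving chain map $\psi:C_*(L)\to C_*(\mathcal T)$, with $\psi(\tau)$ supported in the $\eta$-neighbourhood of $X_\tau$. For each simplex $\rho$ of $\mathcal T$, its indicator cochain $\rho^*$ therefore satisfies
$$\|\psi^*\rho^*\|\le2^{d+1}\theta.$$

For $j=d,d-1,\dots,0$, we construct linear maps $\Theta:C^j(\mathcal T)\to\tilde C^{j-1}(L)$ with
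$$\delta\Theta(\rho^*)=\psi^*\rho^*+\Theta(\delta\rho^*),\qquad\|\Theta(\rho^*)\|=O_d(\theta). \tag{8}$$
For $j=d$, we have $\delta\rho^*=0$, and the right side is a coboundary because $H^d(\mathcal T)=0$. For $j<d$, the right side is a cocycle by (8) in degree $j+1$. It is then a coboundary because $\tilde H^j(L)=0$. In both cases its norm is $O_d(\theta)$, since $\delta\rho^*$ has $O_d(1)$ terms. So Lemma 10 provides $\Theta(\rho^*)$.

For a vertex $\rho$, the cochain $\Theta(\rho^*)\in\tilde C^{-1}(L)$ has norm $0$ or $1$. If $\theta$ is small, it is therefore zero. Sum (8) over all vertices of $\mathcal T$. The constant cochain $\mathbf 1=\sum\rho^*$ is a cocycle, so we get $0=\psi^*\mathbf 1$. But $\psi^*\mathbf 1=\mathbf 1$, because $\psi$ preserves the augmentation. This is a contradiction. ∎

### Proof of Theorem 5(b)

We follow the reduction of [BFL]. Suppose there are $h>0$ halving hyperplanes. Let $K$ be the $(d-1)$-complex generated by the $d$-tuples spanning them. Then $f_{d-1}/f_{d-2}\ge h/n^{d-1}$. Map $K$ to $\mathbb R^{d-1}$ by projecting in a generic direction.

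By Lovász's lemma [Ma, Lemma 11.3.2], a line in this direction meets the relative interiors of $O_d(n^{d-1})$ halving simplices. The projected points are in general position, so any point lies on the boundaries of $O_d(n^{d-1})$ of the simplices they span [Ma, Lemma 9.1.2]. Theorem 4 in dimension $d-1$ now gives
$$\Big(\frac h{n^{d-1}\log n}\Big)^d=O_d(n^{d-1}).$$
Hence $h=O_d(n^{d-1/d}\log n)$. ∎

### Proof of Theorem 5(a)

Theorem 4 gives the statement directly with $\log n$ in place of $\log(2/\varepsilon)$. We remove the dependence on $n$ by sampling.

Let $\varepsilon'=\Omega_d(\varepsilon)$ be the probability that $d+1$ independent uniform points of $S$ form a member of $\mathcal F$. Let $\mu$ be the maximum, over $x\in\mathbb R^d$, of the probability that they form a member whose hull contains $x$. Some point lies in at least $\mu\binom n{d+1}$ hulls, so it suffices to bound $\mu$ from below.

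Draw $d+1$ lists of $m$ independent uniform points of $S$. Define a complex $K$ on the $(d+1)m$ list positions, generated by those transversals whose points form a member of $\mathcal F$. Map it linearly to $\mathbb R^d$. Then $f_{d-1}\le(d+1)m^d$ and $\mathbb Ef_d=\varepsilon'm^{d+1}$. The *depth* of a point is the number of $d$-faces whose images contain it.

The lexicographically least point of a nonempty intersection of finitely many compact convex sets is already the least point of the intersection of at most $d$ of them [Ma, Lemma 8.1.2]. So the maximum depth is attained at one of at most $m^{d(d+1)}$ candidates, indexed by $d$-tuples of transversals. Conditioned on the sample points defining a candidate, its expected depth is at most $\mu m^{d+1}+d(d+1)m^d$.

Changing one sample point changes $f_d$, or the depth of a fixed point, by at most $m^d$. By the bounded differences inequality, a deviation of $m^{d+2/3}$ has probability at most $2\exp(-2m^{1/3}/(d+1))$. For $m$ large in terms of $d$, a union bound gives a sample with
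$$f_d\ge(\varepsilon'-m^{-1/3})m^{d+1},\qquad\text{maximum depth}\le(\mu+2m^{-1/3})m^{d+1}.$$

Take $m=\lceil(A/\varepsilon)^{3(d+2)}\rceil$ with $A=A(d)$ large. Then $f_d/f_{d-1}=\Omega_d(\varepsilon m)$, and Theorem 4 gives
$$\mu+2(\varepsilon/A)^{d+2}\ge c_d\Big(\frac{\varepsilon}{\log(A/\varepsilon)}\Big)^{d+1},$$
with $c_d>0$ independent of $A$. For large $A$, the second term on the left is at most half the right side, for all $0<\varepsilon\le 1$. This proves (a). ∎

## 5. Proof of Theorem 3

We may assume $b<\infty$. Let $g:|K|\to M$ be an almost $q$-embedding, and use coefficients in $\mathbb F_p$. Extend $g_*:Z_k(K)\to H_k(M)$ linearly to a map $\xi$ on $C_k(K)$. Put $s=2q-1$.

If the asserted bound fails with a large enough constant, Theorem 2 gives an $s$-model $\varphi$ for which
$$\psi=g_\#\varphi:C_*(L)\to C_*(M)$$
is zero on $H_k(L)$. The reduced homology of $L$ is concentrated in degree $k$, and $M$ is connected. Since the coefficients form a field, $\psi$ is chain homotopic to the map $\psi_0$ that sends all vertices to one point $x\in M$ and is zero in positive degrees. We rule this out by a chain-level version of Volovikov's argument [Vo].

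Let $G$ be the elementary abelian group of order $q$, permuting $q$ factors by its regular action. For a complex $C$ of $\mathbb F_pG$-modules, let $H_G^*(C)$ be the cohomology of $\operatorname{Hom}_G(\mathcal P\otimes C,\mathbb F_p)$, where $\mathcal P$ is a free resolution of $\mathbb F_p$. For the chains of a $G$-space this is Borel cohomology.

Let $W\subset\mathbb R^q$ be the sum-zero representation. Its mod $p$ Euler class $e\in H^{q-1}(G)$ is not nilpotent. Indeed, $W$ has no trivial summand, so $e$ is a product of nonzero elements of the polynomial part of $H^*(G)$.

Let $Y\subset|L|^q$ be the union of all products of $q$ pairwise disjoint faces.

**Step 1: $e^d\ne0$ in $H^*_G(Y)$.** The $q$-fold pairwise deleted join $J$ of $L$ is the join of $k+1$ chessboard complexes of size $q\times(2q-1)$. Each is $(q-2)$-connected [BLVŽ], so $J$ is $(q(k+1)-2)$-connected. Hence $H^*(G)\to H_G^*(J)$ is injective in degrees up to $q(k+1)-1$. Since $(d+1)(q-1)\le q(k+1)-1$, the class $e^{d+1}$ is nonzero on $J$.

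The join coordinates, minus $1/q$, define an equivariant map $J\to W$ with zero set $Y$. Thus $e$ vanishes on $J\setminus Y$. The open set where all join coordinates are positive retracts equivariantly to $Y$. If $e^d$ vanished on $Y$, it would vanish on this open set, and then $e^{d+1}$ would vanish on $J$.

**Step 2: a class supported on the diagonal.** Let $\Delta_M=\{(y,\dots,y)\}\subset M^q$. The fibre-bundle pair $(M^q,M^q\setminus\Delta_M)\to M$ is $\mathbb F_p$-orientable. Indeed, its orientation system is the $(q-1)$st tensor power of that of $M$, and either $p=2$ or $q-1$ is even.

The cohomology of the pair therefore vanishes below degree $d(q-1)$ and is $\mathbb F_p$ in that degree. The $p$-group $G$ acts trivially on this $\mathbb F_p$. By the Borel spectral sequence, the Thom class has a unique equivariant lift. Let $u\in H_G^{d(q-1)}(M^q)$ be its image.

The class $u$ vanishes on $M^q\setminus\Delta_M$. Over a chart centred at $x$, the pair is $\mathbb R^d\times(W^d,W^d\setminus0)$. So $u$ restricts at $(x,\dots,x)$ to a nonzero multiple of $e^d$.

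**Step 3: the contradiction.** Compose $\psi^{\otimes q}$ with the shuffle product and restrict to the cellular chains of $Y$. This gives an equivariant chain map $\Psi:C_*(Y)\to C_*(M^q)$. By (M1) and the hypothesis on $g$, its image avoids $\Delta_M$. Hence $\Psi^*u=0$.

On the other hand, the $q$th tensor powers of chain homotopic maps induce the same map on $H_G^*$ [May, Lemma 1.1]. So we may compute $\Psi^*u$ using $\psi_0$. By Step 2 it is a nonzero multiple of $e^d$, which is nonzero by Step 1. This is a contradiction. ∎
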